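\documentclass[onecolumn,amsmath,amssymb,aps,nofootinbib]{revtex4-2}
\usepackage{amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\htop}{h_{\rm top}}
\newcommand{\hks}{h_{\rm KS}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}
\title{The finite-scale growth law for chaotic dynamics without uniform hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth rate of an unstable arc of size $\epsilon$ over $n$ steps, uniformly in the resolution. The result covers every $C^\infty$ surface diffeomorphism, three-dimensional flow and area-contracting diffeomorphism, and every ergodic measure with exactly one positive Lyapunov exponent $\lambda$. The arc grows at rate $\lambda$ until time $\log(1/\epsilon)/\lambda$. Afterwards it grows at the largest entropy of an ergodic measure whose stable manifolds it crosses. Neither uniform hyperbolicity nor transitivity is assumed. The main step shows that every smooth curve in these systems has an exponential growth rate, given by the same entropy formula. In class $C^r$ the formula holds above a sharp threshold. For uniformly hyperbolic attractors of any dimension we obtain sharp two-sided bounds. There the limit at fixed resolution, recently claimed to be the Kolmogorov--Sinai entropy, is the topological entropy.
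\end{abstract}
\maketitle

\section{Introduction}

A Lyapunov exponent describes an infinitesimal displacement, whereas an observation follows a set of finite size. To compare the two, Vijayan \cite{Vijayan} introduced the mean logarithmic growth rate $G(\epsilon,n)$ of unstable neighborhoods of radius $\epsilon$. The main claim of that work, derived by a scaling argument, is that for uniformly hyperbolic systems $G(\epsilon,n)$ tends at fixed $\epsilon$ to the Kolmogorov--Sinai entropy $\hks$. The argument uses the linearized dynamics, which applies only while the image of the neighborhood is small. Later growth is dominated by atypical orbits.

Much is known about the fastest possible growth. Newhouse \cite{Newhouse} and Yomdin \cite{Yomdin} identified the maximal volume growth of a $C^\infty$ map with its topological entropy $\htop$, and this underlies a standard numerical method \cite{NP}. Cogswell \cite{Cogswell} and Zang \cite{Zang22} bounded the growth of typical unstable manifolds from below by the metric entropy. The closest earlier work is that of Zang \cite{Zang26} on $C^r$ surface diffeomorphisms. It bounds the growth rate of curves by $\max(\htop,R/r)$, where $R$ is the maximal expansion rate. It also outlines a proof that, for transitive maps, the local unstable manifolds of a measure with entropy above $R/r$ grow at rate $\htop$, and it notes the contrast with $\hks$. Finite-size effects in line stretching have been studied for random flows by Lester and Dentz \cite{LD}. These results do not identify the rate of a curve that grows more slowly than $\htop$, or show that this rate exists. Nor do they give a joint limit in $\epsilon$ and $n$ for a deterministic system.

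We settle both problems for systems with one expanding direction, such as the H\'enon map and the Lorenz flow. Along the way, Zang's upper bound is extended to all dimensions and to noninvertible maps. Our lower bound follows the counting argument of \cite{Newhouse,Cogswell,Zang26}. Our upper bound starts from Yomdin's subdivision of curves. Refinements of that method by Buzzi, Crovisier and Sarig \cite{BCScont} and by Burguet \cite{Burguet} split orbits into expanding and neutral parts. We instead turn the subdivision into a stationary Markov chain of curves, in the spirit of Furstenberg's chains of rescaled measures \cite{Furstenberg}. This produces an invariant measure together with a transverse intersection that ties it to the original curve.

\section{Finite-Scale Geometric Observable}

Let $f$ be a $C^r$ diffeomorphism of a Riemannian manifold $M$, with $1<r\le\infty$. Let $K$ be a compact set with $f(K)\subset\operatorname{int}K$; on a closed manifold one may take $K=M$. All invariant measures are probabilities on $K$, and $\htop$ is the entropy of $f|_K$. An ergodic measure $\nu$ has entropy $h_\nu$ and exponents $\lambda_1\ge\lambda_2\ge\cdots$, counted with multiplicity. Put
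\[
R=\lim_{n\to\infty}\tfrac1n\log^+\sup_K\|Df^n\|,\qquad R/\infty=0 .
\]

Fix an ergodic measure $\rho$. Following \cite{Vijayan}, set $W^u_\epsilon(x)=W^u_\loc(x)\cap B_\epsilon(x)$ and
\begin{equation}
g^n_\epsilon(x)=\frac{\vol f^nW^u_\epsilon(x)}{\vol W^u_\epsilon(x)},\qquad
G(\epsilon,n)=\frac1n\int\log g^n_\epsilon\,d\rho .
\end{equation}
The normalized observable of \cite{Vijayan} is $I=G/\log(1/\epsilon)$. We take $\vol$ to be the volume along the unstable leaf, which is the reading consistent with the tangent-vector computations made there.

We say that $f$ has \emph{one expanding direction} if one of the following holds.
\begin{itemize}
\item[(D)] Every ergodic measure of positive entropy has $\lambda_2<0$.
\item[(F)] $f=\phi^1$ for a $C^r$ flow with $\phi^sK\subset K$ for $s\ge0$, and every ergodic measure of positive entropy has $\lambda_3<0$.
\end{itemize}
By Ruelle's inequality \cite{Ruelle78} for $f$ and $f^{-1}$, positive entropy forces both a positive and a negative exponent. Hence (D) holds for all surface diffeomorphisms, and in any dimension if $Df$ contracts two-dimensional areas on $K$. Condition (F) holds for all three-dimensional flows, with or without equilibria. In case (F) the flow direction supplies $\lambda_2=0$.

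We use the following facts from Pesin theory \cite{Ruelle79,BP}, valid at almost every point $y$ of an ergodic measure. The set $W^s(y)$ of points exponentially asymptotic to $y$ is an immersed $C^r$ manifold. It is tangent at $y$ to the sum of the Oseledets spaces with negative exponents. Its tangent vectors and compact pieces contract at any exponential rate slower than the weakest negative exponent. It contains a compact disc $W^s_\loc(y)$ around $y$. These discs vary continuously in the $C^1$ topology on each of countably many compact \emph{blocks}, whose union has full measure. The same statements for $f^{-1}$ describe $W^u$. We write $D_\delta(x)$ for the part of $W^u_\loc(x)$ within leaf distance $\delta$ of $x$.

For a measure of positive entropy, put $W(y)=W^s(y)$ in case (D) and $W(y)=\bigcup_s\phi^sW^s(y)$ in case (F). This is an immersed hypersurface whose tangent vectors have bounded forward iterates.

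A \emph{curve} is a $C^r$ map $\gamma:[0,1]\to K$, and $|\gamma|=\int|\gamma'|$ is its length. Let $v^-(\gamma)$ and $v^+(\gamma)$ be the lower and upper limits of $\frac1n\log^+|f^n\gamma|$. We say that $\gamma$ \emph{crosses} $\nu$ if, for a set of $y$ of positive outer $\nu$-measure, it meets $W(y)$ transversally at a parameter in $(0,1)$. Define
\begin{equation}
h^*(\gamma)=\sup\{h_\nu:\ \nu\text{ ergodic},\ h_\nu>0,\ \gamma\text{ crosses }\nu\},\qquad\sup\emptyset=0 .
\end{equation}

\begin{theorem}[Finite-scale law]\label{t:law}
Let $f$ have one expanding direction, and let $\rho$ be ergodic with $\lambda:=\lambda_1>0\ge\lambda_2$. Assume $r=\infty$ or $h_\rho>R/r$. There is a constant $h^*_\rho\in[h_\rho,\htop]$ with the following properties for $\rho$-almost every $x$. Every compact arc $\Gamma\subset W^u(x)$ with $x$ in its interior has $h^*(\Gamma)=h^*_\rho$. As $n\to\infty$, uniformly in $0<\epsilon\le1$,
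\begin{equation}\label{e:law}
\frac1n\log g^n_\epsilon(x)=\lambda+(h^*_\rho-\lambda)\Bigl(1-\frac{\log(1/\epsilon)}{\lambda n}\Bigr)^{+}+o(1).
\end{equation}
The same formula holds for $G(\epsilon,n)$.
\end{theorem}

For a Sinai--Ruelle--Bowen (SRB) measure, $\lambda=h_\rho=\hks$. Thus $G$ does have a plateau at $\hks$, but unless $h^*_\rho=\hks$ it ends at time $\log(1/\epsilon)/\lambda$. Theorem~\ref{t:law} rests on a result about arbitrary curves.

\begin{theorem}[Growth of curves]\label{t:curve}
(a) If $f$ has one expanding direction, every curve satisfies
\begin{equation}\label{e:curve}
h^*(\gamma)\le v^-(\gamma)\le v^+(\gamma)\le\max\bigl(h^*(\gamma),R/r\bigr).
\end{equation}
The supremum $h^*(\gamma)$ is attained whenever it exceeds $R/r$. In particular, for $r=\infty$ the growth rate exists and equals $h^*(\gamma)$.

(b) Let $f$ be any $C^r$ map, in any dimension and not necessarily invertible, and let $K$ be compact with $f(K)\subset K$. For every $C^r$-bounded family $\mathcal G$ of curves,
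\[
\limsup_{n\to\infty}\tfrac1n\log\sup_{\gamma\in\mathcal G}|f^n\gamma|\le\max(\htop,R/r).
\]
\end{theorem}

\subsection{The linear regime}

Embed $M$ isometrically in a Euclidean space. Let $F$ be a compactly supported $C^r$ map of that space which, near $K$, is the nearest-point projection to $M$ followed by $f$. Then $DF$ is H\"older continuous and $\|DF^k\|=\|Df^k\|$ on $K$. For $\lambda>0$, call $z\in K$ \emph{$\lambda$-regular} if
\[
\max_{0\le k\le l\le n}\bigl|\log\|Df^{l-k}(f^kz)\|-\lambda(l-k)\bigr|=o(n).
\]

\begin{lemma}\label{l:lin}
(i) If $\nu$ is ergodic with $\lambda_1=\lambda$, then $\nu$-almost every point is $\lambda$-regular.

(ii) A point of $K$ exponentially asymptotic to a $\lambda$-regular point is $\lambda$-regular.

(iii) Let $z$ be $\lambda$-regular and $\eta>0$. There is $c>0$ such that, for large $n$, all $k\le n$ and all $|w-z|\le e^{-(\lambda+\eta)n}$,
\[
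|F^kw-F^kz|\le e^{-cn},\qquad\|DF^k(w)-DF^k(z)\|\le e^{\lambda k-cn}.
\]
\end{lemma}

\begin{proof}
(i) Let $\psi_m=\frac1m\log\|Df^m\|$. Cutting an orbit into pieces of length $m$ and averaging over the $m$ offsets gives
\[
\log\|Df^{l-k}(f^kz)\|\le\sum_{j=k}^{l-1}\psi_m(f^jz)+C_m .
\]
Birkhoff's theorem and $\int\psi_m\,d\nu\to\lambda$ give the upper estimate. The lower one follows from $\|Df^l(z)\|\le\|Df^{l-k}(f^kz)\|\,\|Df^k(z)\|$ and $\log\|Df^j(z)\|=\lambda j+o(j)$.

For the other parts, consider matrices with $\|A_{l-1}\cdots A_k\|\le Ne^{\lambda(l-k)}$ for $0\le k\le l\le n$. Suppose $\|B_j-A_j\|\le\beta$ for $k\le j<l$, and $nN\beta\le1$. Expand the product of the $B_j$ in the differences $B_j-A_j$. A term with $i$ differences has norm at most $N^{i+1}\beta^ie^{\lambda(l-k)}$, so
\begin{equation}\label{e:pert}
\|B_{l-1}\cdots B_k-A_{l-1}\cdots A_k\|\le2nN^2\beta\,e^{\lambda(l-k)}.
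\end{equation}
We take for $A_j$ the derivatives of $F$ along the regular orbit, so that $N=e^{o(n)}$.

(ii) Let $B_j$ be the derivatives along the other orbit. For $j\ge\eta n$, the bound $\beta$ is exponentially small in $n$. Then \eqref{e:pert} gives the required estimate for $k\ge\eta n$. The earlier factors change the logarithm by $O(\eta n)$, and $\eta>0$ is arbitrary.

(iii) Suppose inductively that $\|DF^j\|\le2Ne^{\lambda j}$ on the ball for all $j<k$. Then $|F^jw-F^jz|\le e^{-\eta n/2}$ for these $j$. So \eqref{e:pert} applies to $B_j=DF(F^jw)$ with $\beta\le e^{-2cn}$, where $c>0$ depends only on $\eta$ and the H\"older exponent. This gives the estimate for $DF^k$ and closes the induction.
\end{proof}

Suppose now that $\gamma(t_0)$ is $\lambda$-regular and that the vector $\gamma'(t_0)$ has exponent $\lambda$. Since $\gamma'$ is H\"older, part (iii) gives
\begin{equation}\label{e:speed}
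|(f^n\gamma)'(t)|=e^{\lambda n+o(n)}\quad\text{uniformly for }|t-t_0|\le e^{-(\lambda+\eta)n}.
\end{equation}
The orbits of these points $\gamma(t)$ stay exponentially close to each other up to time $n$.

\subsection{Growth forced by entropy}

Here $f$ has one expanding direction, and $\nu$ is ergodic with $h_\nu>0$ and $\lambda_1=\lambda$. In case (D), read $\phi^s$ as the identity.

\begin{lemma}\label{l:open}
For $\nu$-almost every $y$, if a $C^1$ arc meets $W(y)$ transversally at an interior parameter, then every curve sufficiently $C^1$-close to it crosses $\nu$.
\end{lemma}

\begin{proof}
For some block $\Lambda$, the orbit of $y$ returns infinitely often to the support of $\nu|_\Lambda$. At a late return $k$, the image of the intersection point is interior to $\bigcup_{|s|<S}\phi^sW^s_\loc(f^ky)$, for a suitable $S$. A transverse intersection persists under $C^1$ perturbation of the arc and of the hypersurface. It therefore persists for nearby curves and for all points of $\Lambda$ near $f^ky$. These points have positive measure. Apply $f^{-k}$.
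\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{e:curve}]
Let $\gamma$ cross $\nu$. For $y$ in a set $Y$ of typical points with outer measure $\nu^*(Y)>0$, choose a transverse intersection $z_y=\gamma(t_y)\in W^s(\phi^{s_y}y)$. The flow commutes with $f$, so $\phi^{s_y}y$ is $\lambda$-regular. By Lemma~\ref{l:lin}(ii), so is $z_y$. The maps $Df^n(z_y)$ are bounded on a hyperplane that does not contain $\gamma'(t_y)$. Hence $\gamma'(t_y)$ has exponent $\lambda$, and \eqref{e:speed} applies.

Fix $\eta>0$ and put $T_n(y)=\{t\in[0,1]:|t-t_y|\le e^{-(\lambda+\eta)n}\}$. Any countable decomposition of $Y$ has a piece of positive outer measure. Shrinking $Y$ successively, we may therefore find $\delta,s_*,k_0,n_0$ such that the following hold for $y\in Y$ and $n\ge n_0$.
\begin{enumerate}
\item The $(n,\delta)$ Bowen ball at $y$ has measure at most $e^{-n(h_\nu-\eta)}$. This is the Brin--Katok local entropy formula \cite{BK}.
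\item $d(\phi^{-s_*}f^kz_y,f^ky)<\delta/4$ for $k\ge k_0$.
\item $\operatorname{diam}f^kY<\delta$ for $k<k_0$.
\item For $t\in T_n(y)$, we have $|(f^n\gamma)'(t)|\ge e^{(\lambda-\eta)n}$, and $d(f^k\gamma(t),f^kz_y)\le1/n$ for $k\le n$.
\end{enumerate}
By item 1, a maximal $(n,\delta)$-separated subset of $Y$ has at least $\nu^*(Y)e^{n(h_\nu-\eta)}$ points. By items 2 and 3, the corresponding orbits of $\phi^{-s_*}z_y$ are $(n,\delta/2)$-separated. By item 4, their intervals $T_n(y)$ are disjoint for large $n$, and each contributes at least $e^{-2\eta n}$ to $|f^n\gamma|$. Thus $v^-(\gamma)\ge h_\nu-3\eta$.
\end{proof}

\subsection{Entropy forced by growth}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{t:curve}]
Let $v$ be the upper limit in (b), with $\mathcal G=\{\gamma\}$ for (a), and suppose $v>R/r$. If $r=\infty$, replace $r$ by a finite value for which this still holds. We construct an ergodic $\nu$ with $h_\nu\ge v$. Only the last step uses the hypotheses of (a).

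\emph{Step 1: a tree of curves.} Write $r=k+\alpha$ with $k\ge1$ an integer and $0<\alpha\le1$. Let $g=f^p$ and $L=\max(1,\sup_K\|Dg\|)$. Let $q$ be the least positive integer with $2^{qr}\ge2L$, and choose $Q\ge q$ with $2^Q\ge2L$. Since $v>R/r$, we can fix $p$ so large that
\begin{equation}\label{e:gap}
q\log2<pv .
\end{equation}
Put $b_j=2^{-j}b$, with $b>0$ small. A \emph{chart} is a $C^k$ map $\sigma:[0,1]\to K$ such that $\|\sigma^{(j)}\|_\infty\le b_j$ for $1\le j\le k$ and $\sigma^{(k)}$ has $\alpha$-H\"older constant at most $b_{k+1}$. The charts form a compact set in the $C^k$ topology.

Extend $g$ to the ambient space as we did $f$. By the chain rule, the $j$th of these $k+1$ quantities for $g\circ\sigma$ is at most $Lb_j+O(b^{1+\alpha})$. Fix $b$ so that it is at most $2Lb_j$.

For a closed dyadic interval $J\subset[0,1]$, let $\theta_J$ be the increasing affine map of $[0,1]$ onto $J$, and put $\sigma_J=g\circ\sigma\circ\theta_J$. If $|J|\le2^{-q}$, then $\sigma_J$ satisfies the H\"older bound required of a chart. If $|J|\le2^{-Q}$, it is a chart. Let $\mathcal P(\sigma)$ consist of the maximal dyadic intervals $J$ such that $|J|\le2^{-q}$ and $\sigma_J$ is a chart. They partition $[0,1]$ up to endpoints. We call the corresponding $\sigma_J$ the children of $\sigma$.

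Suppose $J\in\mathcal P(\sigma)$ and $|J|<2^{-q}$, and let $\hat J$ be its dyadic parent. Then $\sigma_{\hat J}$ satisfies the H\"older bound but is not a chart. Take the largest $j\le k$ with $\|\sigma_{\hat J}^{(j)}\|_\infty>b_j$. This derivative oscillates by at most $b_{j+1}=b_j/2$, so its component in some fixed direction is everywhere at least $b_j/2$. Rescaling to $J$ gives
\begin{equation}\label{e:nd}
\langle e,\sigma_J^{(j)}(t)\rangle\ge4^{-k-1}b\quad\text{for all }t,\text{ for some }1\le j\le k\text{ and some unit vector }e.
\end{equation}
This is a closed condition. By Rolle's theorem it implies that $\sigma_J'$ has finitely many zeros.

Each curve of $\mathcal G$ splits into a bounded number of charts. If a chart $\sigma$ has $N_n$ descendants in generation $n$, then $|g^n\sigma|\le bN_n$. Along a sequence of $n$ we can therefore choose one of these initial charts with $\log N_n\ge n(pv-o(1))$.

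\emph{Step 2: a stationary chain.} Let $\Omega$ be the compact space of pairs $\omega=(\sigma,\mathcal P)$, where $\sigma$ is a chart and $\mathcal P$ is any partition of $[0,1]$ into dyadic intervals with lengths in $[2^{-Q},2^{-q}]$. We record the partition because $\mathcal P(\sigma)$ need not be continuous in $\sigma$.

Choose one of the $N_n$ branches uniformly at random. It gives intervals $J_i$ and states $\omega_i=(\sigma_i,\mathcal P(\sigma_i))$ with $\sigma_{i+1}=(\sigma_i)_{J_i}$. Let $\Pi_n$ be the average over $i<n$ of the laws of $(\omega_i,J_i,\omega_{i+1})$, and let $H$ denote Shannon entropy. The state $\omega_i$ is determined by $J_0,\dots,J_{i-1}$. The chain rule and concavity therefore give
\[
\log N_n=H(J_0,\dots,J_{n-1})\le\sum_{i<n}H(J_i\mid\omega_i)\le nH_{\Pi_n}(J\mid\omega).
\]
Let $\Pi$ be a weak limit of the $\Pi_n$. Its two marginals on $\Omega$ agree. The quantity $H_\Pi(J\mid\omega)$ is the infimum of $H_\Pi(J\mid\zeta)$ over finite partitions $\zeta$ of $\Omega$ with null boundaries. Hence $H_\Pi(J\mid\omega)\ge pv$.

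Disintegrating $\Pi$ over its first coordinate gives a transition kernel $\omega\mapsto(J,\omega')$ and a stationary law. That law is a mixture of ergodic stationary laws for the same kernel \cite{Kifer}, and $H(J\mid\omega)$ is the integral of a fixed function of $\omega$. Choosing a component, we obtain an ergodic stationary Markov chain, again written $(\omega_i,J_i)_{i\in\mathbb Z}$ with $\omega_i=(\sigma_i,\mathcal P_i)$, such that
\begin{equation}\label{e:ent}
H(J_0\mid\omega_0)\ge pv>q\log2 .
\end{equation}
Closed conditions pass to $\Pi$ and to almost every component. So we may assume that, almost surely:
\begin{itemize}
\item $J_i\in\mathcal P_i$ and $\sigma_{i+1}=(\sigma_i)_{J_i}$;
\item $\sigma_{i+1}$ satisfies \eqref{e:nd} whenever $|J_i|<2^{-q}$;
\item $\sigma_i$ is a $C^1$ limit of reparametrized pieces of iterates of curves in $\mathcal G$.
\end{itemize}
The intervals $\theta_{J_i}\circ\cdots\circ\theta_{J_{i+m}}([0,1])$ shrink to a point $t_i$, and $t_i=\theta_{J_i}(t_{i+1})$. The points $x_i=\sigma_i(t_i)$ satisfy $gx_i=x_{i+1}$. Thus the law $\mu$ of $x_0$ is invariant and ergodic for $g$.

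\emph{Step 3: the conditional law of $t_0$ given $\omega_0$ has no atoms.} Let $u(\omega_0)$ be the mass of its largest atom. By the Markov property, for every $t$,
\[
\mathbb P(t_0=t\mid\omega_0)\le\mathbb E\bigl[1_{\{t\in J_0\}}\,u(\omega_1)\mid\omega_0\bigr].
\]
In particular $u(\omega_0)\le\mathbb E[u(\omega_1)\mid\omega_0]$. Stationarity forces equality, and ergodicity then makes $u$ constant. Suppose $u>0$, and let $t$ be a largest atom. The inequality gives $\mathbb P(t\in J_0\mid\omega_0)=1$. At most two intervals of $\mathcal P_0$ contain $t$, so $H(J_0\mid\omega_0)\le\log2$. This contradicts \eqref{e:ent}. It follows also that $t_0$ is almost surely interior to $J_0$.

\emph{Step 4: $\sigma_0'(t_0)\ne0$ almost surely.} By \eqref{e:ent}, the event $|J_{-1}|<2^{-q}$ has positive probability. On this event $\sigma_0'$ has finitely many zeros, which $t_0$ avoids by Step 3. Moreover,
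\begin{equation}\label{e:vel}
\sigma_{i+1}'(t_{i+1})=|J_i|\,Dg(x_i)\,\sigma_i'(t_i).
\end{equation}
So the event $\sigma_1'(t_1)\ne0$ is contained in the event $\sigma_0'(t_0)\ne0$. They have the same positive probability, which is one by ergodicity.

\emph{Step 5: $h_\mu(g)\ge pv$.} Let $\mathcal F_i$ be generated by the $\omega_j$ with $j\le i$ and the $J_j$ with $j<i$. We first show that $\mathcal F_0$ and $(x_j)_{j\le0}$ determine $J_0$.

Put $\Theta_m=\theta_{J_{-m}}\circ\cdots\circ\theta_{J_{-1}}$. The interval $\Theta_m([0,1])$ has length at most $2^{-m}$ and contains $t_{-m}=\Theta_m(t_0)$. By Step 4 and recurrence, $|\sigma_{-m}'(t_{-m})|$ stays away from zero along a sequence of $m$. The derivatives of charts are equicontinuous, so $\sigma_{-m}\circ\Theta_m$ is injective for some $m$. The least such $m$ is $\mathcal F_0$-measurable. Then $x_{-m}=\sigma_{-m}\circ\Theta_m(t_0)$ determines $t_0$, and $t_0$ and $\mathcal P_0$ determine $J_0$.

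Given $\eta>0$, martingale convergence now provides a finite partition $\xi$ of $K$ and an integer $m$ with
\[
H\bigl(J_0\mid\mathcal F_0,\xi(x_{-m}),\dots,\xi(x_0)\bigr)<\eta .
\]
Let $Z=(\xi(x_0),\dots,\xi(x_{n-1}))$. Since $\mathcal F_{i+1}$ contains both $\mathcal F_i$ and $J_i$, telescoping gives
\begin{align*}
H(Z)&\ge\sum_{i=m}^{n-1}\bigl[H(Z\mid\mathcal F_i)-H(Z\mid\mathcal F_i,J_i)\bigr]\\
&=\sum_{i=m}^{n-1}\bigl[H(J_i\mid\mathcal F_i)-H(J_i\mid\mathcal F_i,Z)\bigr]\ge(n-m)(pv-\eta).
\end{align*}
The last inequality uses the Markov property and \eqref{e:ent}. Hence $h_\mu(g)\ge pv$. The measure $\nu=\frac1p\sum_{i<p}f^i_*\mu$ is ergodic for $f$, with $h_\nu=h_\mu(g)/p\ge v$. The variational principle now proves (b).

\emph{Step 6: in case (a), $\gamma$ crosses $\nu$.} By \eqref{e:vel}, $|Dg^{-m}\sigma_0'(t_0)|\le2^{-m}b$. The point $x_0$ is $\nu$-typical because $\mu\le p\nu$. So the nonzero vector $\sigma_0'(t_0)$ spans the unstable Oseledets line, and $\sigma_0$ meets $W(x_0)$ transversally at the interior parameter $t_0$. Pieces of iterates of $\gamma$ converge to $\sigma_0$. By Lemma~\ref{l:open} one of them crosses $\nu$, and hence so does $\gamma$. With the lower bound already proved,
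\[
v^+(\gamma)=v\le h_\nu\le h^*(\gamma)\le v^-(\gamma).
\]
This proves \eqref{e:curve} and shows that $\nu$ attains the supremum.
\end{proof}

On a closed manifold, apply (b) to coordinate segments and use Fubini's theorem. This bounds the growth rate of $\int\|Df^n\|\,dx$ by $\max(\htop,R/r)$ in every dimension. For a $C^r$ interval map with $\htop\ge R/r$, part (b) and the known reverse inequality \cite{Newhouse} give $\htop=\lim\frac1n\log^+\int|(f^n)'|$. This answers the question on interval maps raised in \cite{Zang26}.

\subsection{Non-uniformly hyperbolic dynamics}

\begin{proof}[Proof of Theorem~\ref{t:law}]
Let $x$ be typical, and let $\Gamma\subset W^u(x)$ be a compact arc with $x$ in its interior. It lies in $K$, because its backward iterates eventually do. If $h_\rho>0$, Lemma~\ref{l:open} shows that $\Gamma$ crosses $\rho$. Thus $h^*(\Gamma)\ge h_\rho$, and under either hypothesis Theorem~\ref{t:curve} gives
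\begin{equation}\label{e:arc}
\tfrac1n\log|f^n\Gamma|\to h^*(\Gamma).
\end{equation}
We may write $\log$ for $\log^+$ here, since \eqref{e:speed} excludes exponential decay.

The function $\lim_{\delta\to0}h^*(D_\delta(x))$ is measurable and invariant by \eqref{e:arc}. It is therefore almost everywhere a constant $h^*_\rho\in[h_\rho,\htop]$, and $h^*(\Gamma)\ge h^*_\rho$. Given $\eta>0$, choose $\delta$ and a set of positive measure on which $W^u_\loc(y)$ extends a distance $\delta$ on both sides of $y$ and $h^*(D_\delta(y))\le h^*_\rho+\eta$. At a late visit of $f^{-m}x$ to this set, $f^{-m}\Gamma\subset D_\delta(f^{-m}x)$. Hence $h^*(\Gamma)\le h^*_\rho+\eta$, which proves the first assertion.

Since $W^u_\loc(x)$ is a compact embedded arc, there is $c=c(x)>0$ with $D_{c\epsilon}(x)\subset W^u_\epsilon(x)\subset D_{\epsilon/c}(x)$ for all $\epsilon\le1$. Write $\epsilon=e^{-an}$ and $\Psi_n(a)=\frac1n\log|f^nW^u_\epsilon(x)|$. Then $\frac1n\log g^n_\epsilon(x)=\Psi_n(a)+a+O(1/n)$. We must show that, uniformly in $a\ge0$,
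\begin{equation}\label{e:psi}
\Psi_n(a)\to\begin{cases}h^*_\rho(1-a/\lambda),&a\le\lambda,\\ \lambda-a,&a\ge\lambda.\end{cases}
\end{equation}
For $a=0$ this follows from \eqref{e:arc}. For $a>\lambda$ it follows from \eqref{e:speed}, uniformly on $a\ge2\lambda$.

Let $0<a<\lambda$ and $0<\eta<\lambda-a$. Choose a set $E$ of positive measure and constants $C,\delta$ such that, for $y\in E$, the arc $W^u_\loc(y)$ extends a distance $\delta$ on both sides of $y$ and, for all $j\ge0$,
\[
\bigl|\log|f^jW^u_\loc(y)|-jh^*_\rho\bigr|\le\eta j+C,\qquad|f^{-j}W^u_\loc(y)|\le Ce^{-(\lambda-\eta)j}.
\]
By Birkhoff's theorem, for each $\beta\in(0,1)$ there are times $m=\beta n+o(n)$ with $f^mx\in E$.

If $\beta<a/\lambda$, then \eqref{e:speed} at time $m$ shows that $f^mW^u_\epsilon(x)\subset W^u_\loc(f^mx)$ for large $n$. Hence $\limsup\Psi_n(a)\le(1-\beta)(h^*_\rho+\eta)$.

If $\beta>a/(\lambda-\eta)$, backward contraction gives $f^mW^u_\epsilon(x)\supset W^u_\loc(f^mx)$ for large $n$. Hence $\liminf\Psi_n(a)\ge(1-\beta)(h^*_\rho-\eta)$.

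Letting $\beta\to a/\lambda$ and $\eta\to0$ proves \eqref{e:psi} at every $a\ne\lambda$. Each $\Psi_n$ is monotone and the limit is continuous, so the convergence is uniform on $[0,2\lambda]$. Finally, $\frac1n\log g^n_\epsilon(x)$ is bounded uniformly in $x$, $\epsilon$ and $n$. Dominated convergence gives the statement for $G$.
\end{proof}

On surfaces, the possible rates are discrete away from zero.

\begin{corollary}\label{c:disc}
Let $f$ be a $C^\infty$ diffeomorphism of a closed surface. Every positive growth rate of a curve is the topological entropy of a homoclinic class. For each $\chi>0$, only finitely many rates exceed $\chi$. If $f$ is transitive on $\bigcap_{n\ge0}f^nK$, every curve in $K$ has rate $0$ or $\htop$, and $h^*_\rho=\htop$ whenever $h_\rho>0$.
\end{corollary}

\begin{proof}
We use the following results of Buzzi, Crovisier and Sarig \cite{BCS}. Every ergodic measure of positive entropy is carried by a homoclinic class. Two such measures on one homoclinic class, or on one transitive compact set, are homoclinically related. Only finitely many classes have entropy above $\chi$. By Theorem~\ref{t:curve} and the variational principle, it remains to show that a curve crossing $\nu$ crosses every related measure $\nu'$ of positive entropy.

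The relation implies that, for $\nu$-almost every $y$, some compact arc $\Gamma\subset W^u(y)$ meets the stable manifold of a $\nu'$-typical point transversally. If $\gamma$ meets $W^s(y)$ transversally, the inclination lemma \cite[Lemma 2.7]{BCS} gives pieces of iterates of $\gamma$ that converge to $\Gamma$ in the $C^1$ topology. Lemma~\ref{l:open} completes the proof.
\end{proof}

\subsection{Uniformly hyperbolic dynamics}

With several expanding directions, a ball reaches unit size at different times in different directions. The fastest and slowest of them bound the crossover.

\begin{theorem}\label{t:unif}
Let $\rho$ be the SRB measure of a transitive uniformly hyperbolic attractor, with positive exponents $\lambda_1\ge\dots\ge\lambda_d$. Let $\htop$ be the entropy of the attractor, and put
\[
\Phi_i(\epsilon,n)=\hks+(\htop-\hks)\Bigl(1-\frac{\log(1/\epsilon)}{\lambda_in}\Bigr)^+ .
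\]
There is $\epsilon_0>0$ such that, as $n\to\infty$, uniformly in $0<\epsilon\le\epsilon_0$,
\begin{equation}\label{e:unif}
\Phi_d(\epsilon,n)-o(1)\le G(\epsilon,n)\le\Phi_1(\epsilon,n)+o(1).
\end{equation}
\end{theorem}

The bounds coincide when $\lambda_1=\lambda_d$. At fixed $\epsilon$ they reduce to the classical limit $\htop$.

\begin{proof}
Let $U_n$ be the unstable Jacobian of $f^n$. We use the following standard consequences of Markov partitions and SRB theory \cite{Bowen,BP}. The Jacobian $U_m$ has bounded distortion on pieces of leaves that stay small for $m$ steps. For each small $\delta$, $\vol f^jD_\delta(y)=e^{j\htop+o(j)}$ uniformly in $y$. The conditional densities of $\rho$ on local unstable leaves lie between positive constants. Finally, $\int\log U_1\,d\rho=\hks$.

Let $A_\epsilon\psi(x)$ be the volume average of $\psi$ over $W^u_\epsilon(x)$, so that $g^n_\epsilon=A_\epsilon U_n$. These facts and Fubini's theorem on leaves give
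\begin{equation}\label{e:avg}
\int A_\epsilon\psi\,d\rho\le C\int\psi\,d\rho\quad(\psi\ge0),\qquad\int U_j\,d\rho\le e^{j\htop+o(j)} .
\end{equation}
By compactness it suffices to treat sequences with $\log(1/\epsilon)/n\to a\in[0,\infty]$. Since $\frac1n\log g^n_\epsilon$ is bounded, it suffices to prove the bounds with probability tending to one.

For the upper bound let $m=\lfloor\beta n\rfloor$, where $0<\beta<\min(1,a/\lambda_1)$, or $\beta=0$ if $a=0$. By Lemma~\ref{l:lin}(iii), $W^u_\epsilon(x)$ stays small for $m$ steps. Bounded distortion gives
\[
g^n_\epsilon(x)\le C\,U_m(x)\,A_\epsilon(U_{n-m}\circ f^m)(x).
\]
By \eqref{e:avg} and invariance, the last factor has mean at most $e^{(n-m)\htop+o(n)}$. Markov's inequality and Birkhoff's theorem give $\frac1n\log g^n_\epsilon\le\beta\hks+(1-\beta)\htop+\eta$ with probability tending to one. Let $\beta\to\min(1,a/\lambda_1)$ and $\eta\to0$.

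For the lower bound take $m=n$ if $a\ge\lambda_d$. Otherwise take $m=\lfloor\beta n\rfloor$ with $a/\lambda_d<\beta<1$. Let $E_n$ be the set of $z$ such that $U_m(z)\ge e^{m(\hks-\eta)}$ and, in the second case, $f^{-m}D_\delta(f^mz)\subset D_{\epsilon/2}(z)$. Birkhoff's theorem, backward contraction and invariance give $\rho(E_n)\to1$.

Apply \eqref{e:avg} to the indicator of the complement of $E_n$. With probability tending to one, $E_n$ fills at least half of $W^u_{\epsilon/2}(x)$. The set $S=f^m(E_n\cap W^u_{\epsilon/2}(x))$ then has volume at least $c\epsilon^de^{m(\hks-\eta)}$. This settles the case $m=n$.

In the second case, a maximal subset of $S$ that is $3\delta$-separated in the leaf has at least $c'\vol S$ points. The $\delta$-discs around them are disjoint and lie in $f^mW^u_\epsilon(x)$. Each grows to volume $e^{(n-m)\htop+o(n)}$. Hence $\frac1n\log g^n_\epsilon\ge\beta(\hks-\eta)+(1-\beta)\htop-o(1)$. Let $\beta\to a/\lambda_d$ and $\eta\to0$.
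\end{proof}

\subsection{Critical dynamics and transient chaos}

For a $C^\infty$ system with one expanding direction, Theorem~\ref{t:curve} gives an exact criterion for subexponential growth: the curve must cross no measure of positive entropy. This applies near critical attractors, which have no positive exponent and hence no unstable arcs, even when chaos is present elsewhere. If $\htop=0$ and $\rho$ is a saddle orbit of a period-doubling cascade, Theorem~\ref{t:law} gives
\[
G(\epsilon,n)=\min\bigl(\lambda,\log(1/\epsilon)/n\bigr)+o(1).
\]

Theorem~\ref{t:law} also applies to chaotic saddles, since $\rho$ need not be an SRB measure. For the natural measure of a hyperbolic saddle on a surface, $\lambda=h_\rho+\kappa$, where $\kappa$ is the escape rate \cite{Bowen}. The observable then passes from $h_\rho+\kappa$ to $h^*_\rho$. The survival-conditioned averages of \cite{Vijayan} discard escaping orbits. They define a different quantity, which we do not treat.

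\section{Analytical Validations}

\subsection{Hyperbolic case: perturbed cat map}

For small $c\ne0$, the torus map
\[
f_c(x,y)=(2x+y+c\sin2\pi x,\ x+y+c\sin2\pi x)
\]
is Anosov, preserves area, and has $\htop=\log\frac{3+\sqrt5}2$. If area had maximal entropy, $\log U_1$ would be cohomologous to the constant $\htop$ \cite{Bowen}. But the derivative at the fixed point $0$ has determinant $1$ and trace $3+2\pi c$, so its exponent is not $\htop$. Thus $\hks<\htop=\lim_nG(\epsilon,n)$, and the limit claimed in \cite{Vijayan} fails for this analytic map.

Now take the product of $f_c^2$ with a linear Anosov map of the two-torus. The linear factor adds its exponent to each of $G$, $\hks$ and $\htop$, and leaves the crossover time unchanged. If this exponent is the smaller of the two, the upper bound in \eqref{e:unif} is attained. If it is the larger, the lower bound is attained. Both bounds are therefore sharp.

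\subsection{Non-hyperbolic case: H\'enon map and Lorenz flow}

The H\'enon map with $a=1.4$ and $b=0.3$ has a trapping region \cite{Henon}, so \eqref{e:law} holds for each ergodic measure there with a positive exponent. The computation in \cite{Vijayan} iterates tangent vectors. It therefore samples the branch $n\le\log(1/\epsilon)/\lambda$ and returns the Lyapunov exponent, about $0.419$.

The restriction of the map to a large disc extends to a diffeomorphism of the sphere, so Corollary~\ref{c:disc} applies as well. If the attracting set is transitive, which is not proved at these parameters, the second branch tends to $\htop$ for every measure of positive entropy. A rigorous lower bound for this entropy is $0.4646$ \cite{NBGM}.

The Lorenz equations have a trapping ellipsoid and satisfy (F) once the vector field is cut off far away. Theorems~\ref{t:law} and~\ref{t:curve} thus apply at all positive parameter values. A measure ergodic for the flow is ergodic for all but countably many of its time maps, and any of these may serve as $f$.

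\subsection{Sharpness of the hypotheses}

The threshold $R/r$ cannot be lowered, by an example of the type given in \cite{Yomdin}. On the torus let $f(x,y)=(x,u(y))$, where $u$ is a smooth circle diffeomorphism with $0<u'\le e^R$ and $u(y)=e^Ry$ near $0$. Then $\htop=0$. Take disjoint intervals of length comparable to $n^{-2}$. On the $n$th, place $\lfloor e^{nR/r}/n^3\rfloor$ identical smooth bumps of height $ce^{-nR}$. Their $C^r$ norm is $O(n^{-r})$, so the resulting graph $\gamma$ is a $C^r$ curve. After $n$ steps these bumps have height $c$. Hence $v^\pm(\gamma)=R/r$, whereas $h^*(\gamma)=0$.

Without one expanding direction, the growth rate need not exist even for $r=\infty$. Let $g$ be a smooth orientation-preserving diffeomorphism of $S^2$ with a two-symbol horseshoe, and let $\gamma_0$ be a curve with rate $v>0$. Let $g_s$ be an isotopy from the identity to $g$. Let $\chi:S^2\to[0,1]$ be smooth and equal to the symbol, $0$ or $1$, on the horseshoe. Put
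\[
f(z,w)=(gz,\ g_{\chi(z)}w).
\]
The $n$th image of $\{z\}\times\gamma_0$ has length $|g^{k_n}\gamma_0|$, where $k_n$ counts the ones among the first $n$ symbols of $z$. Choose $z$ so that $k_n/n$ has lower limit $0$ and upper limit $1$. Then $v^-=0<v=v^+$.

\section{Conclusion}

In smooth systems with one expanding direction, two constants determine the finite-scale observable to leading order at every resolution. The Lyapunov exponent governs an unstable arc until it reaches unit size. The largest entropy of a measure that it crosses governs it afterwards. The same entropy formula gives the growth rate of every smooth curve, without transitivity or uniform hyperbolicity.

For an SRB measure, the observable thus estimates the Kolmogorov--Sinai entropy in the window $1\ll n\le\log(1/\epsilon)/\lambda$. Two questions remain: the size of the error term in \eqref{e:law}, and the exact crossover for attractors with several distinct positive exponents, for which Theorem~\ref{t:unif} gives sharp bounds only.

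\end{document}
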